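\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A sphere of wells]{A sphere of wells: Brownian motion of the
magnetization in long-range XY and Heisenberg ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Langevin dynamics of the XY and Heisenberg ferromagnets
on a $d$-dimensional torus, with couplings decaying as
$|z|^{-d-\alpha}$, $0<\alpha<\min\{1,d/2\}$. At every fixed temperature
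at which the spontaneous magnetization is positive, we prove that the
direction of the magnetization converges, in a time-scale of the order
of the volume, to Brownian motion on the sphere. We also prove that the
state of the process is close in total variation to a mixture of ordered
states whose weights solve the heat equation.
\end{abstract}

\maketitle

\section{Introduction}

The martingale approach to metastability \cite{bl} replaces a large
Markov process by a small one, which only records the well being
visited. Landim, Loulakis and Mourragui \cite{llm} described the aim of
the theory in three steps: find the slow variable, prove that its
finite-dimensional distributions converge to those of a Markov process,
and express the state of the system as a mixture of measures attached to
the wells. They gave sufficient conditions for this when there are
finitely many wells of equal depth.

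The abstract theory has since been completed by a resolvent criterion
\cite{lms} and extended to countably many wells \cite{kl}. The
difficulty is to apply it to a lattice system at a \emph{fixed}
temperature. Each well then carries an entropy proportional to the
volume, and one must prove that the process forgets everything except
the well before the well changes. In this article we carry out the three
steps for a basic source of wells of equal depth, the breaking of a
continuous symmetry.

Let $\bb S$ be the unit sphere of $\bb R^N$, where $N=2$ (XY model) or
$N=3$ (Heisenberg model). Let $\bb T_L=(\bb Z/L\bb Z)^d$, with $L$ even,
and let $V=L^d$. Fix $\kappa\ge0$, $\lambda>0$, $\alpha>0$, and set
\begin{equation*}
J(z)\;=\;\kappa\,\mb 1\{|z|=1\}\;+\;\lambda\,|z|^{-d-\alpha}\;,\qquad
z\in\bb Z^d\setminus\{0\}\;,
\end{equation*}
where $|\cdot|$ is the Euclidean norm. The inverse temperature is
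included in $\kappa$ and $\lambda$. Let $\bar J=\sum_zJ(z)$ and, for
$x\ne y$ in $\bb T_L$, let $J_{xy}=\sum_{n\in\bb Z^d}J(x-y+Ln)$. The
Gibbs measure on $\bb S^{\bb T_L}$ is
\begin{equation*}
\mu_L(d\sigma)\;=\;\frac1{Z_L}\,e^{-H(\sigma)}\,d\sigma\;,\qquad
H(\sigma)\;=\;\frac14\sum_{x\ne y}J_{xy}\,|\sigma_x-\sigma_y|^2\;.
\end{equation*}
The Langevin dynamics $\sigma(t)$ is the diffusion with generator
$\sum_x(\Delta_x-\nabla_xH\cdot\nabla_x)$, where $\nabla_x$ and
$\Delta_x$ are the spherical gradient and Laplacian in $\sigma_x$. It is
reversible with respect to $\mu_L$.

\smallskip\noindent{\bf The wells.} Denote the magnetization and its
direction by
\begin{equation*}
M(\sigma)\;=\;\frac1V\sum_x\sigma_x\;,\qquad \Theta\;=\;M/|M|\;.
\end{equation*}
The spontaneous magnetization $m$ is the supremum of $|\rho(\sigma_0)|$
over the translation invariant Gibbs states $\rho$ on $\bb Z^d$. If
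$\alpha<\min\{2,d\}$, it is positive for large $\lambda$ \cite{fils}.
When $m>0$ there is one well $\{\Theta=e\}$ for each $e\in\bb S$.

\smallskip\noindent{\bf The time scale.} No energy barrier separates the
wells. The variable $\Theta$ is slow only because $V$ spins have to turn
together, and it is expected to diffuse on $\bb S$ in a time of order
$V$. This is the starting assumption of Brown's theory of single-domain
magnetic particles \cite{brown}. For lattice models, a heuristic
derivation and simulations can be found in \cite{pv}.

\smallskip\noindent{\bf Model reduction.} Since this time-scale is
polynomial, the usual exponential bounds on the mixing time of a well
are useless. One needs a bound much smaller than $V$, and there are two
obstacles. First, the spin waves are massless, so that correlations
inside a well are not summable. Second, a typical configuration contains
local defects whose energy is of order $\log V$. A defect protected by a
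barrier comparable to its energy could survive longer than the direction
$\Theta$ itself.

\smallskip\noindent{\bf Previous results.} Bertini, Giacomin and Poquet
\cite{bgp} proved that the phase of the mean-field XY model converges to
a Brownian motion. In that model the empirical measure is itself a
Markov process. Relaxation times of $O(N)$ models are known in mean
field \cite{bm} and on one-dimensional chains \cite{cos}. Reduced
processes with a continuous state space were obtained in \cite{gl} for
the Kawasaki dynamics at vanishing temperature, and in \cite{agl} for
zero-range processes, whose stationary measure is a conditioned product
measure. We do not know of an earlier derivation of the rotational
diffusion for a Heisenberg ferromagnet with a summable interaction at a
fixed temperature.

\smallskip\noindent{\bf The method.} We remove the interaction one
length scale at a time by stochastic localization \cite{eldan, ce, bbd}.
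The part which has been removed acts on the spins as a random field. As
in \cite{aegp}, we only control typical fields. Down to the length
$r=(\log V)^{1/(d-\alpha)}$, all these fields point in almost the same
direction, and the Lee--Yang theorem bounds the covariance of the spins
at any temperature. This takes care of the spin waves.

Defects appear at the length $r$. We show that they have no barrier of
order $\log V$: a defect can be shrunk to a point by rotating the spins
one at a time. This is a positive temperature version of Derrick's
scaling argument \cite{derrick}.

\section{Notation and Results}

Throughout the article we assume that
\begin{equation}\label{hyp}
N\in\{2,3\}\;,\qquad d\ge1\;,\qquad 0<\alpha<\min\{1,d/2\}\;,\qquad m>0\;.
\end{equation}
In particular, the temperature need not be low, and the long-range part
of the interaction may be arbitrarily weak.

Let $\bb E_\sigma$, $\bb E_\nu$ be the expectations for the dynamics
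started from a configuration $\sigma$ or from a measure $\nu$. Let
$\mu^e_L$, $e\in\bb S$, be the rotation covariant version of
$\mu_L(\,\cdot\,|\,\Theta=e)$. Denote by $X(t)$ the Brownian motion on
$\bb S$ with generator $\Delta$, and by $\mb E_e$ the expectation when
$X(0)=e$.

Define the time-scale $\theta_L$ by
\begin{equation}\label{theta}
\bb E_{\mu_L}\big[\,\Theta(\sigma(0))\cdot\Theta(\sigma(\theta_L))\,\big]
\;=\;\exp\{-(N-1)\}\;.
\end{equation}
There is a unique solution because, by reversibility, the
autocorrelation decreases strictly from $1$ to $0$. Let
$X_L(t)=\Theta(\sigma(t\theta_L))$.

\smallskip\noindent{\bf Convergence of the finite-dimensional
distributions.} Our main result is the following.

\begin{theorem}\label{t1}
Assume \eqref{hyp}.
\begin{enumerate}
\item[(a)] $\theta_L\le V$ and $\liminf_L\theta_L/V\ge m^2$.
\item[(b)] For all $t_1,\dots,t_k\ge0$ and all continuous
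$F:\bb S^k\to\bb R$,
\begin{equation*}
\bb E_\sigma\big[F(X_L(t_1),\dots,X_L(t_k))\big]\;-\;
\mb E_{\Theta(\sigma)}\big[F(X(t_1),\dots,X(t_k))\big]
\end{equation*}
converges to $0$ in $L^2(\mu_L)$ as $L\to\infty$.
\item[(c)] Starting from $\mu^e_L$, the process $M(\sigma(t\theta_L))$
converges in law in $C(\bb R_+,\bb R^N)$ to $mX(t)$, with $X(0)=e$.
\end{enumerate}
\end{theorem}

\smallskip\noindent{\bf Convergence of the states.} The slow variable
determines the law of the whole configuration.

\begin{theorem}\label{t2}
Assume \eqref{hyp}. Let $\nu_L$ be initial distributions whose densities
with respect to $\mu_L$ are uniformly integrable. Let $\nu_L(t)$ be the
law of $\sigma(t\theta_L)$, and let $p^L_t$ be the law of $X(t)$ when
$X(0)$ is distributed as $\Theta$ under $\nu_L$. Then, for every $t>0$,
\begin{equation*}
\lim_{L\to\infty}\Big\Vert\,\nu_L(t)-\int_{\bb S}\mu^e_L\;p^L_t(de)\,
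\Big\Vert_{\rm TV}\;=\;0\;.
\end{equation*}
\end{theorem}

\smallskip\noindent{\bf Mixing inside the wells.} Both theorems follow
from a separation of time-scales. Denote the Dirichlet form by
$D_L(f)=\sum_x\mu_L(|\nabla_xf|^2)$.

\begin{theorem}\label{t3}
Assume \eqref{hyp}. For every $\delta>0$ there is a sequence
$\epsilon_L\to0$ such that, for all smooth $f$,
\begin{equation*}
\mu_L\big(\Var(f\,|\,\Theta)\big)\;\le\;L^{2\alpha+\delta}\,D_L(f)
\;+\;\epsilon_L\,\Vert f\Vert_\infty^2\;.
\end{equation*}
\end{theorem}

Since $2\alpha<d$, this says that $\Theta$ is the only slow variable in
the time-scale $V$. It plays the role of conditions (M1), (M2) of
\cite{llm}.

\begin{remark}[On the hypotheses]
The nearest-neighbor model, $\lambda=0$, is not covered. The condition
$\alpha<1$ makes the cost $r^{d-1}$ of a microscopic cut negligible
compared with the energy $r^{d-\alpha}$ of a defect. The condition
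$N\le3$ is only used in Lemma \ref{ly}. The Lee--Yang theorem has
recently been extended to all $N$ \cite{sun}, but we need it with
complex transverse fields, and we prove that version only for $N\le3$.
We do not prove that $\theta_L/V$ converges.
\end{remark}

In Section \ref{s3} we deduce Theorems \ref{t1} and \ref{t2} from
Theorem \ref{t3}. Section \ref{s4} contains equilibrium estimates. In
Section \ref{s5} we reduce Theorem \ref{t3} to two propositions, which
are proved in Sections \ref{s6} and \ref{s7}. The appendix contains the
localization inequality and the Lee--Yang estimate. We write $\mu$ for
$\mu_L$ and take $L$ large. The constants $c$, $C$ do not depend on $L$
or $f$.

\section{Convergence of the finite-dimensional distributions and of the
state}\label{s3}

In this section we assume Theorem \ref{t3}. Let $P_t$ be the semigroup
of the dynamics. The map $\iota F=F\circ\Theta$ is an isometry from
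$L^2(\bb S)$, with the uniform probability measure, into $L^2(\mu)$. Its
adjoint is $\iota^*f(e)=\mu^e_L(f)$. Since
$D_L(P_sf)\le\Vert f\Vert_2^2/s$, Theorem \ref{t3} gives
\begin{equation}\label{31}
\Vert P_{s_L}f_L-\iota\iota^*P_{s_L}f_L\Vert_2\;\to\;0
\qquad\text{if }\ \Vert f_L\Vert_\infty\le C\ \text{ and }\ s_L\ge cV\;.
\end{equation}

Let $Y_{ab}=\sum_x(\sigma^a_x\partial_{\sigma^b_x}-
\sigma^b_x\partial_{\sigma^a_x})$, $a<b$, be the generators of the
global rotations. As $\iota^*$ commutes with rotations, the Schwarz
inequality yields
\begin{equation}\label{32}
\int_{\bb S}|\nabla\iota^*f|^2\;\le\;\sum_{a<b}\Vert Y_{ab}f\Vert_2^2
\;\le\;V\,D_L(f)\;.
\end{equation}
We also use that $|M|\to m$ in $\mu$-probability, which is proved in
Lemma \ref{l41}.

\begin{lemma}\label{l31}
Assertion {\rm (a)} of Theorem \ref{t1} holds. Moreover, for all
$F\in L^2(\bb S)$ and $t\ge0$,
$\Vert P_{t\theta_L}\iota F-\iota e^{t\Delta}F\Vert_2\to0$.
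\end{lemma}

\begin{proof}
We have $\sum_{x,a}|\nabla_xM^a|^2=(N-1)/V$. The decomposition into
forward and backward martingales \cite{lz} and Burkholder's inequality
give, for $M_t=M(\sigma(tV))$ in equilibrium,
\begin{equation}\label{33}
\bb E_\mu|M_t-M_0|^2\;\le\;2(N-1)t\;,\qquad
\bb E_\mu|M_t-M_0|^4\;\le\;Ct^2\;.
\end{equation}

The operator $\iota^*P_{tV}\iota$ commutes with $O(N)$. It therefore
acts on the spherical harmonics of degree $k$ as a scalar
$\gamma^L_k(t)\in[0,1]$, non-increasing in $t$, and
\begin{equation*}
\gamma^L_k(t)\;=\;\bb E_\mu\big[\,G_k\big(\Theta(\sigma(0))\cdot
\Theta(\sigma(tV))\big)\big]\;.
\end{equation*}
Here $G_k$ is the Chebyshev ($N=2$) or Legendre ($N=3$) polynomial, so
that $G_k(1)=1$ and $G_k'(1)=k(k+N-2)/(N-1)$.

Every subsequence has a further subsequence along which all
$\gamma^L_k$ converge pointwise, to $\gamma_k$ say. By \eqref{31},
$\gamma_k(t+s)=\gamma_k(t)\gamma_k(s)$. By \eqref{33}, and since
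$|M|\to m$,
\begin{equation*}
1-\gamma_1(t)\;\le\;(N-1)\,t/m^2\;,\qquad
1-\gamma_k(t)\;=\;G_k'(1)\,(1-\gamma_1(t))+O(t^2)\;.
\end{equation*}
Hence $\gamma_k(t)=\exp\{-Dk(k+N-2)t\}$ for some $D\le m^{-2}$.

The functions $f=P_s\Theta^a$ satisfy $\sum Y_{ab}^2f=-(N-1)f$. By
\eqref{32}, $(N-1)\Vert f\Vert_2^2\le VD_L(f)$, so that
$\gamma_1^L(t)\le e^{-(N-1)t}$. Thus $\theta_L\le V$ and $D\ge1$. By
\eqref{theta}, $\theta_L/V\to1/D$ along the subsequence, which proves
(a). Together with \eqref{31}, this also proves the second assertion for
spherical harmonics. The general case follows by density.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t1}}]
For $F=F_1\otimes\dots\otimes F_k$, assertion (b) follows from the
Markov property and Lemma \ref{l31}, by induction on $k$. Such products
span a dense subspace of $C(\bb S^k)$.

By \eqref{33}, the process $M(\sigma(t\theta_L))$ is tight in
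equilibrium. By (b), it converges to $mX(t)$ with $X(0)$ uniform. Apply
to the whole trajectory a uniformly chosen element of $O(N)$ which maps
$\Theta(\sigma(0))$ to $e$. This produces the process started from
$\mu^e_L$, and (c) follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t2}}]
Let $f_L=d\nu_L/d\mu$. We have to show that
$P_{t\theta_L}f_L-\iota e^{t\Delta}\iota^*f_L\to0$ in $L^1(\mu)$. By
truncation, we may assume that $\Vert f_L\Vert_\infty\le C$. By
\eqref{31}, it is enough to prove that
$F_L=\iota^*P_{t\theta_L}f_L-e^{t\Delta}\iota^*f_L$ vanishes in
$L^2(\bb S)$. By Lemma \ref{l31} and duality, $F_L\to0$ weakly. By
\eqref{32}, $F_L$ is bounded in $H^1(\bb S)$, so the convergence is
strong.
\end{proof}

\section{Equilibrium estimates}\label{s4}

In this section we show that the length of the magnetization is
deterministic.

\smallskip\noindent{\bf Gaussian domination.} Write
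$H(\sigma)=\frac12\langle\sigma,\mathsf A\sigma\rangle$, where
$(\mathsf Av)_x=\sum_yJ_{xy}(v_x-v_y)$. The eigenvalue of $\mathsf A$ at
the wave number $k\in[-\pi,\pi]^d$ is at least $c|k|^\alpha$. The
function $|z|^{-d-\alpha}$ is a positive mixture of Yukawa potentials,
so $J$ is reflection positive. Therefore \cite{fils, biskup}, for all
$\varphi:\bb T_L\to\bb R^N$,
\begin{equation}\label{gd}
\mu\big(e^{\langle\sigma,\mathsf A\varphi\rangle}\big)\;\le\;
e^{\langle\varphi,\mathsf A\varphi\rangle/2}\;.
\end{equation}
Let $\mathsf A^{-1}$ vanish on constants. By \eqref{gd}, each coordinate
of $\sum_xv_x(\sigma_x-M)$ is sub-Gaussian with variance parameter
$\langle v,\mathsf A^{-1}v\rangle$. Splitting the Fourier sum at
$|k|=1/\ell$, we get
\begin{equation}\label{42}
\langle v,\mathsf A^{-1}v\rangle\;\le\;C\ell^{\alpha-d}\qquad
\text{if }\ 0\le v\le C\ell^{-d},\quad \textstyle\sum_xv_x\le2,\quad
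1\le\ell\le L\;.
\end{equation}

\smallskip\noindent{\bf Concavity.} Let $\ms G$ be the set of Bernstein
functions $g$ (that is, $g\ge0$ and $g'$ is completely monotone) such
that $g(y)\le\sqrt y$. It is compact for locally uniform convergence on
$[0,\infty)$, and this convergence implies that of all derivatives on
$(0,\infty)$ \cite[Chapter 3]{ssv}. The only affine element of $\ms G$
is $0$. For every other element, $-g''$ is positive and non-increasing.

Consider a ferromagnet on $V$ sites with arbitrary non-negative
isotropic pair couplings. Let $Z(h)$ be its partition function in a
uniform field of strength $h$. This is an even entire function of
exponential type, whose zeros are imaginary by Lemma \ref{ly}. Hence
$Z(h)=Z(0)\prod_j(1+h^2/a_j^2)$ with $a_j$ real, and for every $t>0$,
\begin{equation}\label{43}
y\;\mapsto\;\frac1{tV}\log\frac{Z(t\sqrt y)}{Z(0)}
\qquad\text{belongs to }\ms G\;.
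\end{equation}

\smallskip\noindent{\bf Decomposition of the interaction.} Fix a smooth
radial probability density $u$ on $\bb R^d$, supported in
$\{|z|\le1/2\}$, and let $q=u*u$. By scaling, there is $c_1>0$ such
that, with $\varrho_t=(c_1/t)^{1/\alpha}$,
\begin{equation}\label{44}
\lambda|z|^{-d-\alpha}\;=\;\int_0^\infty q_t(z)\,dt\;,\qquad
q_t(z)\;=\;\varrho_t^{-d}\,q(z/\varrho_t)\;.
\end{equation}
Each $q_t$ is non-negative, positive definite and of range $\varrho_t$.

Let $M_\ell(x)$ be the average of $\sigma$ over $x+\{0,\dots,\ell-1\}^d$,
and let $M_\ell=M_\ell(0)$. The next proof uses the variational formula
of Lebowitz and Penrose \cite{lp}.

\begin{lemma}\label{l41}
As $\ell\to\infty$ along powers of $2$, $\rho((|M_\ell|-m)^2)\to0$
uniformly over the translation invariant Gibbs states $\rho$. Moreover,
$|M|\to m$ in $\mu$-probability.
\end{lemma}

\begin{proof}
For a translation invariant measure $\rho$, let $\Phi(\rho)$ be its
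entropy minus its energy, per site. The Gibbs states are the maximizers
of $\Phi$ \cite[Chapter 15]{georgii}. Let $A_t=\int_0^tq_s\,ds$ and
$t'=\sum_zA_t(z)$, so that $t'/t\to1$ as $t\to0$. Set
\begin{equation*}
\Phi_t(\rho)=\Phi(\rho)-\frac12\sum_zA_t(z)\,\rho(\sigma_0\cdot\sigma_z)\;,
\qquad p_t(h)=\sup_\rho\big\{\Phi_t(\rho)+h\,\rho(\sigma^1_0)\big\}\;.
\end{equation*}
Up to a constant, $p_t$ is the pressure of a ferromagnet. By \eqref{43},
the function $g_t(y)=[p_t(t'\sqrt y)-p_t(0)]/t'$ belongs to $\ms G$.

Since $A_t$ is positive definite,
$\Phi(\rho)\ge\Phi_t(\rho)+t'|\rho(\sigma_0)|^2/2$. Hence
$\sup\Phi\ge p_t(h)-h^2/2t'$ for all $h$. On the other hand, let $\rho$
be an ergodic Gibbs state with $|\rho(\sigma_0)|=m'$, rotated so that
$\rho(\sigma_0^1)=m'$. By the ergodic theorem, as $t\to0$,
\begin{equation*}
\sup\Phi\;=\;\Phi_t(\rho)+t'm'^2/2+o(t)\;\le\;p_t(t'm')-t'm'^2/2+o(t)\;.
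\end{equation*}
Thus $m'^2$ maximizes $g(y)-y/2$ for every limit point $g\in\ms G$ of
$g_t$. This maximizer is unique, so $m'$ does not depend on $\rho$, and
$m'=m$.

It follows that $\rho(|M_\ell|)\ge m$ and
$\rho(|M_\ell|^2)\downarrow m^2$ for every translation invariant Gibbs
state. The convergence is uniform by Dini's theorem, which gives the
first assertion. The second one follows because the limit points of
$\mu_L$ are such states and, by \eqref{42},
$\mu(|M_\ell-M|^2)\le C\ell^{\alpha-d}$.
\end{proof}

\section{Mixing inside the wells}\label{s5}

In this section we prove Theorem \ref{t3}. Define the length $r$ by
\begin{equation*}
r^{d-\alpha}\;=\;\log V\;.
\end{equation*}
Given $K\ge1$, let $\ms B$ be the family of the $V$ cubes of side
$2\lceil Kr\rceil$ in $\bb T_L$. For a smooth function $f$, let
\begin{equation*}
f_B\;=\;\mu(f\,|\,\sigma_{B^c})\;,\qquad
\Gamma\;=\;\sum_{B\in\ms B}(f-f_B)^2\;.
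\end{equation*}
We rely on the following two estimates.

\begin{proposition}\label{p1}
Fix $\delta,K_0,c_0>0$. There is $K$ such that the following holds for
large $L$. Let
\begin{equation*}
\nu(d\sigma)\;\propto\;\exp\Big\{\sum_{\{x,y\}}\tilde J_{xy}\,
\sigma_x\cdot\sigma_y+\sum_xh_x\cdot\sigma_x\Big\}\,d\sigma\;,
\end{equation*}
where $0\le\tilde J_{xy}\le J_{xy}\mb 1\{|x-y|\le K_0r\}$ and, for some
$e\in\bb S$, $c_0r^{-\alpha}\le h_x\cdot e\le1$ for all $x$. Then
$\Var_\nu f\le V^\delta\,\nu(\Gamma)+V^{-3}\Vert f\Vert^2_\infty$.
\end{proposition}

\begin{proposition}\label{p2}
Fix $\delta>0$ and $K\ge1$. For large $L$,
$\mu(\Gamma)\le V^\delta D_L(f)+V^{-3}\Vert f\Vert^2_\infty$.
\end{proposition}

\begin{proof}[{\bf Proof of Theorem \ref{t3}}]
Assume that $\Vert f\Vert_\infty\le1$. Fix a small $\delta>0$, and then
$\varepsilon>0$ much smaller than $m\delta$. Define $t_0<t_1$ by
$\varrho_{t_0}=L^{1+\delta}$ and $\varrho_{t_1}=K_0r$, where $K_0$ is
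chosen below.

Let $Q_t(x,y)$ be the periodization of $q_t(x-y)$. By Poisson summation,
$Q_t(x,y)=V^{-1}+O(V^{-10})$ for $t\le t_0$. We redefine $Q_t(x,y)$ to
be exactly $V^{-1}$ for these $t$, and modify the couplings accordingly.
This multiplies $\mu$ by a rotation invariant density which tends
uniformly to $1$. The assertion of the theorem, and every estimate for
$\mu$ used below, is thereby affected by at most a factor $2$. We keep
the notation $\mu$.

\smallskip\noindent{\sl A. The random field.} Let $\sigma$ have law
$\mu$, and consider the localization \eqref{loc} of the vector $\sigma$
with the matrices $Q_t$:
\begin{equation*}
h_t\;=\;\int_0^tQ_s\sigma\,ds+\int_0^tQ_s^{1/2}\,dB_s\;.
\end{equation*}
Let $\mc F_t$ be the filtration of $h$ and $\mu_t$ the law of $\sigma$
given $\mc F_t$. By \eqref{44}, $\mu_t$ is a ferromagnet in the field
$h_t$, with couplings $\kappa\mb 1\{|x-y|=1\}+\int_t^\infty Q_s(x,y)ds$.

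Let $\ms A$ be the event that, for all $x$ and all $t\in[t_0,t_1]$,
\begin{equation*}
|(Q_t\sigma)_x-M|\;\le\;\varepsilon\;,\qquad
|h_t(x)/t-M|\;\le\;2\varepsilon\;.
\end{equation*}
We claim that $P(\ms A^c)\le V^{-3}$ if $K_0$ is large. The row sums of
$Q_t$ are $1+o(1)$. Hence, by \eqref{42}, for fixed $x$ and $t$,
\begin{equation*}
P\big(|(Q_t\sigma)_x-M|>\varepsilon/2\big)\;\le\;
C\exp\{-c\,\varepsilon^2K_0^{d-\alpha}\log V\}\;,
\end{equation*}
where $c$ does not depend on $K_0$. As $(Q_t\sigma)_x$ is uniformly
Lipschitz in $\log t$, a union bound over $x$ and over $O(\log V)$
values of $t$ controls the first condition. The martingale part of
$h_t(x)$ has variance at most
$Ct\min\{\varrho_t,L\}^{-d}\le Ct^2(K_0r)^{\alpha-d}$. The Gaussian
maximal inequality on dyadic time intervals then controls the second
condition, and the claim follows.

Write $h_{t_0}=t_0\sqrt y\,e$, with $e\in\bb S$. This field does not
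depend on $x$, and
\begin{equation}\label{51}
\sqrt y\,e\;=\;M+(t_0V)^{-1/2}\,W\;,
\end{equation}
where $W$ is a standard Gaussian vector independent of $\sigma$. Since
$t_0V\to\infty$, Lemma \ref{l41} shows that the event
$G=\{m^2/2\le y\le2\}$ has probability tending to $1$.

\smallskip\noindent{\sl B. From $t_0$ to $t_1$.} Let $\tau$ be the first
time $t\ge t_0$ at which $P(\ms A^c|\mc F_t)\ge\varepsilon$. By Doob's
inequality, $P(\tau\le t_1)\le CV^{-3}$. For $t\in[t_0,t_1]$ with
$t<\tau$, every $\mc F_t$-measurable consequence of $\ms A$ holds, and
$\ms A^c$ has conditional probability less than $\varepsilon$. Therefore
\begin{equation*}
|h_t(x)/t-\sqrt y\,e|\;\le\;4\varepsilon\;,\qquad
\sum_zQ_t(x,z)\,\mu_t(e\cdot\sigma_z)\;\le\;\sqrt y+5\varepsilon\;.
\end{equation*}
On $G$, apply Lemma \ref{ly}(b) with the axis $e$. If $\mathsf m$ is the
diagonal matrix with entries $\mu_t(e\cdot\sigma_z)$, the norm of
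$Q_t^{1/2}\mathsf mQ_t^{1/2}$ is at most the largest row sum of
$Q_t\mathsf m$. Hence
\begin{equation*}
\big\Vert Q_t^{1/2}\Cov_{\mu_t}(\sigma)\,Q_t^{1/2}\big\Vert\;\le\;
\frac{2(\sqrt y+5\varepsilon)}{t(\sqrt y-4\varepsilon)}\;\le\;
\frac{2+\delta}t\;\cdot
\end{equation*}
On $G\cap\{\tau>t_1\}$, the measure $\mu_{t_1}$ satisfies the hypotheses
of Proposition \ref{p1}. By \eqref{locineq}, applied up to
$\tau\wedge t_1$, and by Propositions \ref{p1} and \ref{p2},
\begin{equation}\label{52}
\begin{aligned}
E\big[\Var_{\mu_{t_0}}f\,;\,G\big]\;&\le\;(t_1/t_0)^{2+\delta}\,
\big\{V^\delta\mu(\Gamma)+CV^{-3}\big\}\\
&\le\;L^{2\alpha+C\delta}\,D_L(f)+V^{-1}\;,
\end{aligned}
\end{equation}
where the constant in the exponent depends only on $d$.

\smallskip\noindent{\sl C. The length of the field.} Write
$\mu_{t_0}(f)=F(y,e)$. By \eqref{51}, $e$ is uniform and independent of
$y$, and the density of $y$ is proportional to
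\begin{equation*}
y^{N/2-1}\exp\big\{t_0V\,(g_L(y)-y/2)\big\}\;,
\end{equation*}
where $g_L\in\ms G$ is of the form \eqref{43}. No subsequence of $g_L$
converges to $0$, for otherwise $y$ would tend to $0$ in probability. By
compactness of $\ms G$, $-g_L''\ge c$ on $(0,2]$. Thus the law of $y$
given $G$ is uniformly log-concave, and satisfies a Poincar\'e
inequality with constant $C/(t_0V)$.

By Lemma \ref{ly}(b), on $G$,
\begin{equation*}
(\partial_yF)^2\;=\;\frac{t_0^2}{4y}\,
\Cov_{\mu_{t_0}}\Big(f,\sum_xe\cdot\sigma_x\Big)^2\;\le\;
C\,t_0V\,\Var_{\mu_{t_0}}f\;.
\end{equation*}
Let $F_0(e)=E[f\,|\,e]$. Since $F_0$ is the best approximation of $f$ by
a function of $e$, we conclude that
\begin{equation}\label{53}
E\big[(f-F_0(e))^2\big]\;\le\;C\,E\big[\Var_{\mu_{t_0}}f\,;\,G\big]
+4P(G^c)\;.
\end{equation}

\smallskip\noindent{\sl D. The direction of the field.} As in
\eqref{32}, $\int|\nabla F_0|^2\le VD_L(f)$. The joint law of $(e,M)$ is
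rotation invariant. Hence, given $|M|$ and the distance from $e$ to
$\Theta$, each point of the geodesic between them is uniform on $\bb S$.
By \eqref{51},
\begin{equation*}
E\big[(F_0(e)-F_0(\Theta))^2\big]\;\le\;\frac C{t_0V}\,VD_L(f)
+4\,\mu(|M|<m/2)\;.
\end{equation*}
Since $1/t_0\le CL^{2\alpha}$ and $\delta$ is arbitrary, the theorem
follows from this bound, \eqref{52} and \eqref{53}.
\end{proof}

\section{Ferromagnets in a field}\label{s6}

In this section we prove Proposition \ref{p1}. We may take $e$ to be the
first coordinate vector and $\Vert f\Vert_\infty\le1$. Let
$h=c_0r^{-\alpha}$. Since $\alpha<d/2$, we have $1/h\le(\log V)^{1-c}$,
so that
\begin{equation}\label{61}
\exp\{Ch^{-1}\log^2h\}\;=\;V^{o(1)}\;.
\end{equation}

Write $\sigma_x=(\phi_x,\pi_x)$, with $\phi_x=s_xa_x$, $s_x=\pm1$ and
$a_x=(1-|\pi_x|^2)^{1/2}$. Given $\pi$, the signs $s$ form an Ising
model with couplings and fields
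\begin{equation}\label{62}
I_{xy}\;=\;\tilde J_{xy}\,a_xa_y\;,\qquad b_x\;=\;h^1_x\,a_x\;\ge\;h\,a_x\;.
\end{equation}
We first study this model, for arbitrary $a_x\in(0,1]$.

\begin{lemma}\label{l61}
Suppose that flipping $s_x$ changes the function $\Psi(s)$ by at most
$2c_x$. Then, in the model \eqref{62},
\begin{equation*}
\Var\Psi\;\le\;\sum_x\frac{c_x^2}{b_x}\;,\qquad
\Var\Psi\;\le\;\Big(1+\frac{\bar J}h\Big)\sum_xc_x^2\;.
\end{equation*}
The first bound holds for all couplings with values in $[0,\infty]$.
\end{lemma}

\begin{proof}
The functions $\sum_xc_xs_x\pm\Psi$ are increasing. By the FKG
inequality, $\Var\Psi\le\sum_{x,y}c_xc_yC_{xy}$, where
$C_{xy}=\Cov(s_x,s_y)\ge0$. By the GHS inequality, the mean of $s_x$ in
the field $ub$ is concave in $u\ge0$, so that $\sum_yC_{xy}b_y\le1$. The
first bound follows by Schur's test.

For $y\ne x$ we may replace $s_y$ by $\tanh(b_y+\sum_zI_{yz}s_z)$ in
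$C_{xy}$. By FKG again, $C_{xy}\le\sum_zI_{yz}C_{xz}$. Hence
$\sum_yC_{xy}\le1+\bar J\sum_za_zC_{xz}\le1+\bar J/h$.
\end{proof}

\begin{lemma}\label{l62}
If $K$ is large enough then, for large $L$ and uniformly in $\pi$,
\begin{equation*}
\Var_\nu(f\,|\,\pi)\;\le\;V^{\delta/2}\,\nu(\Gamma\,|\,\pi)+V^{-4}\;.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $\pi$. Let $\omega$ be the Edwards--Sokal configuration: given $s$,
each edge with $s_x=s_y$ is open independently with probability
$1-e^{-2I_{xy}}$. The weight of a compatible pair $(s,\omega)$ is
\begin{equation}\label{63}
e^{\langle b,s\rangle}\prod_{\{x,y\}\in\omega}(e^{2I_{xy}}-1)\;.
\end{equation}
For $U\subset\bb T_L$, let $s^U$ be $s$ flipped on $U$, and let $a(U)$,
$b(U)$ be the sums of $a_x$, $b_x$ over $U$.

\smallskip\noindent{\sl A. Reduction to cluster flips.} We use the edge
localization of \cite{cjmyz}. Give each edge an exponential clock of
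rate $2I_{xy}$. When it rings, reveal the edge if $s_x=s_y$. At time
$1$, the revealed edges form $\omega$. At time $u\le1$, the conditional
law of $s$ is the Ising model with fields $b$ and couplings $(1-u)I$,
except that the revealed edges have infinite coupling. In this model
$P(s_x=s_y)\ge1/2$. Hence the conditional variance of $f$ decreases in
mean at the rate
\begin{equation*}
\sum_{\{x,y\}}2I_{xy}\,\frac{\Cov(f,\mb 1\{s_x=s_y\})^2}{P(s_x=s_y)}
\;\le\;\sum_{\{x,y\}}I_{xy}\Cov(f,s_xs_y)^2\;.
\end{equation*}
The function $\Psi=\sum v_{xy}I_{xy}^{1/2}s_xs_y$ satisfies the
hypothesis of Lemma \ref{l61} with
$c_x^2\le\bar Ja_x\sum_yv_{xy}^2$. Thus
$\Var\Psi\le(2\bar J/h)\sum v_{xy}^2$ and, by duality, the rate is at
most $(2\bar J/h)\Var f$.

Given $\omega$, the signs of the clusters are independent. By Gronwall's
lemma and the Efron--Stein inequality,
\begin{equation}\label{64}
\Var f\;\le\;e^{2\bar J/h}\;E\sum_{S}\big(f(s)-f(s^S)\big)^2\;,
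\end{equation}
where the sum is over the negative clusters $S$. A cluster is negative
with probability at most $e^{-2b(S)}$, so those with $b(S)>3\log V$
contribute at most $4V^{-5}$ to the expectation. Singletons contribute
at most $CE[\Gamma]$, because one flip changes the weight of $s$ by a
bounded factor. From now on $|S|\ge2$ and $a(S)\le3h^{-1}\log V$.

\smallskip\noindent{\sl B. Flipping a cluster block by block.} Let
$\ell=\lceil Kr\rceil$. Partition $\bb T_L$ by a grid into boxes with
sides in $[\ell,2\ell]$, and consider the $\ell$ translates of this
partition by $j(1,\dots,1)$, $0\le j<\ell$. Let $W_j(S)$ be the sum of
$I_{xy}$ over the edges which touch $S$ and join two different boxes of
the $j$-th partition. Two sites are separated by at most $d|x-y|$
partitions, and $\sum_y\tilde J_{xy}|x-y|\le Cr^{1-\alpha}$. Hence there
is $j$ such that
\begin{equation}\label{65}
W_j(S)\;\le\;C\,a(S)\,r^{1-\alpha}/\ell\;\le\;(C/K)\log V\;\le\;
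(\delta/8)\log V\;,
\end{equation}
provided $K$ is large.

Enumerate the boxes of this partition as $R_1,R_2,\dots$, and let
$U_i=R_1\cup\dots\cup R_i$. Let $B_i\in\ms B$ be the cube which contains
$R_i$ and has the same lowest corner. The function $f_{B_i}$ takes the
same value at $s^{S\cap U_{i-1}}$ and at $s^{S\cap U_i}$. By the Schwarz
inequality with weights $a(S\cap R_i)$,
\begin{equation}\label{66}
\big(f(s)-f(s^S)\big)^2\;\le\;2a(S)\sum_i\sum_{z\in S\cap R_i}\frac1{a_z}
\sum_{U\in\{U_{i-1},U_i\}}(f-f_{B_i})^2(s^{S\cap U})\;.
\end{equation}

\smallskip\noindent{\sl C. Congestion.} Fix $j$, a union $U$ of boxes, a
site $z$ and a sign configuration $\eta$. Let $\ms E$ be the event that
the cluster $S$ of $z$ is negative, is not a singleton, satisfies
$W_j(S)\le(\delta/8)\log V$, and that $s^{S\cap U}=\eta$. We claim that
\begin{equation}\label{67}
P(\ms E)\;\le\;2\bar Ja_z\,V^{\delta/4}\,P(s=\eta)\;.
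\end{equation}

Let $E_1$ be the set of edges with $\eta_x=\eta_y$, and $E_2$ the set of
the other edges between $U$ and $U^c$. On $\ms E$, the configuration
$\omega$ determines $s$, and $\langle b,s\rangle\le\langle b,\eta\rangle$.
Moreover, $\omega\subset E_1\cup E_2$, and all its edges in $E_2$ lie in
$S$.

Let $\tilde\omega$ be independent percolation on $E_1\cup E_2$ with
parameters $1-e^{-2I_{xy}}$. For each $\omega$ occurring in $\ms E$,
consider the event that $\tilde\omega$ agrees with $\omega$ on $E_1$ and
on the edges of $E_2$ which touch $S$. Its probability is at least
\begin{equation*}
V^{-\delta/4}\,\exp\Big\{-2\sum_{E_1}I_{xy}\Big\}
\prod_{\{x,y\}\in\omega}(e^{2I_{xy}}-1)\;.
\end{equation*}
These events are disjoint, since one recovers $\omega$ from
$\tilde\omega$ by deleting the edges of $E_2$ outside the cluster of
$z$. Each of them implies that $z$ is not isolated in $\tilde\omega$,
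which has probability at most $2\bar Ja_z$. Since the total weight
\eqref{63} of $\{s=\eta\}$ is
$\exp\{\langle b,\eta\rangle+2\sum_{E_1}I_{xy}\}$, summing over $\omega$
gives \eqref{67}.

By \eqref{66} and \eqref{67}, the remaining clusters contribute at most
$(\log V)^CV^{\delta/4}E[\Gamma]$ to the expectation in \eqref{64}. The
lemma follows from \eqref{61}.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{p1}}]
We localize the vector $\pi$ until it is almost independent of $s$. This
does not change the law of $s$ given $\pi$. Since
$-|\pi_x|^2=\phi_x^2-1$, all the measures which appear below are covered
by Lemma \ref{ly}, with longitudinal fields $h^1_x\ge h$.

\smallskip\noindent{\sl A. Removing the transverse couplings.} Localize
$\pi$ during one unit of time, with the positive semi-definite matrix
$\tilde J+\bar J\,{\rm Id}$. At time $u$ the transverse couplings are
$(1-u)\tilde J$. By Lemma \ref{ly}(b), the factor lost in
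\eqref{locineq} is at most $e^{4\bar J/h}$.

\smallskip\noindent{\sl B. Concentrating the transverse components.}
Continue with the identity matrix during a time $T=h^{-3}$. At time $t$
of this stage, the law of $\sigma_x$ given the other spins has a density
proportional to
\begin{equation*}
\exp\{\Phi_x\phi-\psi(\pi)\}\;,\qquad
\Phi_x=h^1_x+\sum_y\tilde J_{xy}\phi_y\;,\qquad
\psi(\pi)=\frac{t+\bar J}2|\pi|^2-p\cdot\pi\;,
\end{equation*}
for some vector $p$. Let $\pi^*$ minimize $\psi$ on the unit ball, and
let $T'=\max\{t+\bar J,|p|\}$. The function $\psi$ is $2T'$-Lipschitz
and $\psi(\pi)-\psi(\pi^*)\ge T'|\pi-\pi^*|^2/2$. As $\Phi_x$ is
bounded, the probability that $|\pi-\pi^*|>v$ is at most
$CT'^2e^{-T'v^2/2}$. Let $a^*=(1-|\pi^*|^2)^{1/2}$ and note that
$|a-a^*|^2\le2|\pi-\pi^*|$. We obtain, uniformly in $p$,
\begin{equation}\label{68}
E|\pi-\pi^*|^2\;\le\;C\beta_t^2\;,\qquad E|a-a^*|^2\;\le\;C\beta_t\;,
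\qquad \beta_t^2=\frac{\log(2+t)}{2+t}\;\cdot
\end{equation}
The same bounds hold given $s_x$.

Let $k_x$ be a coordinate of $\pi_x$, and $\hat k_x$ its conditional
expectation given the other spins. By \eqref{68}, $\hat k_x$ is a
$C\beta_t$-Lipschitz function of $\Phi_x$, and $\Var k_x\le C\beta_t^2$.
For $y\ne x$, let $E_y$ and $\Cov_y$ refer to the law of $\sigma_y$
given the other spins. Then
\begin{equation*}
\Cov(k_x,k_y)\;=\;\Cov(\hat k_x,k_y)\;=\;
E\big[\Cov_y(\hat k_x,k_y)\big]+\Cov(E_y\hat k_x,\hat k_y)\;.
\end{equation*}
The first term is bounded by $C\beta_t^2\tilde J_{xy}$. The derivative
of $E_y\hat k_x$ in $\phi_z$ is bounded by
$C\beta_t(\tilde J_{xz}+\tilde J_{xy}\tilde J_{yz})$. The field $\phi$
is now a scalar ferromagnet and satisfies the FKG inequality. Hence
\cite{newman}, the second term is bounded by
\begin{equation*}
C\beta_t^2\sum_{z,z'}(\tilde J_{xz}+\tilde J_{xy}\tilde J_{yz})\,
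\tilde J_{yz'}\,\Cov(\phi_z,\phi_{z'})\;.
\end{equation*}
By Lemma \ref{ly}(b), $\sum_{z'}\Cov(\phi_z,\phi_{z'})\le2/h$. Summing
over $y$ gives $\Vert\Cov(\pi)\Vert\le C\beta_t^2/h$. Denote by $\nu'$
the random measure at the end of this stage. By \eqref{locineq} and
\eqref{61},
\begin{equation}\label{69}
\Var_\nu f\;\le\;V^{o(1)}\,E\big[\Var_{\nu'}f\big]\;.
\end{equation}
In the next step, all expectations refer to $\nu'$.

\smallskip\noindent{\sl C. Decoupling $s$ and $\pi$.} Condition on $s$.
By \eqref{68}, the Dobrushin coefficients of the variables
$(a_x,\pi_x)$, for the Wasserstein distance associated with the
Euclidean metric, are at most $C\beta_T\tilde J_{xy}$. By \cite{wu}, a
Dobrushin matrix with spectral radius at most $1/2$ implies that, for
all functions $F$,
\begin{equation}\label{610}
E\big[\Var(F\,|\,s)\big]\;\le\;2\sum_xE\big[\Var(F\,|\,s,(\pi_y)_{y\ne x})\big]\;.
\end{equation}

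We now use a trickle-down argument in the spirit of \cite{opp}. Let
$\gamma<1$ be the largest eigenvalue of $g\mapsto E[\,E[g|\pi]\,|\,s]$
on the centered functions of $s$. Let $g$ be a normalized eigenfunction,
and $F=E[g|\pi]$. Then
\begin{equation}\label{611}
E\big[\Var(g\,|\,\pi)\big]=1-\gamma\;,\qquad
E\big[\Var(F\,|\,s)\big]=\gamma(1-\gamma)\;.
\end{equation}
The function $F$ depends only on $a$. Fix $a$, and let $\Lambda_x$ be
the maximum of $|\partial_{a_x}F|$ when the $x$-th coordinate varies in
$[0,1]$. Suppose it is attained at $a'_x$. Differentiating the Ising
weights shows that
\begin{equation*}
\Lambda_x\;=\;\big|\Cov\big(g,\chi_x(s_x\Phi_x)\,|\,\pi\big)\big|\;,
\qquad \chi_x(v)\;=\;(v-v_0)\,e^{(a'_x-a_x)v}/Z_0\;,
\end{equation*}
where the constants $|v_0|$ and $1/Z_0$ are at most $C$. Flipping $s_y$
changes $\sum_xv_x\chi_x(s_x\Phi_x)$ by at most
$C|v_y|+C\sum_x\tilde J_{xy}|v_x|$. By the second bound of Lemma
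\ref{l61} and duality,
$\sum_x\Lambda_x^2\le(C/h)\Var(g|\pi)$. Hence, by \eqref{68},
\eqref{610} and \eqref{611},
\begin{equation*}
\gamma(1-\gamma)\;\le\;C\beta_T\,h^{-1}(1-\gamma)\;.
\end{equation*}
Since $\beta_T/h\to0$, the maximal correlation $\sqrt\gamma$ between $s$
and $\pi$ is at most $1/2$. Consequently
\begin{equation*}
\Var_{\nu'}f\;\le\;2E\big[\Var(f\,|\,s)\big]+2E\big[\Var(f\,|\,\pi)\big]\;.
\end{equation*}
The first term is at most $4\nu'(\Gamma)$ by \eqref{610}, and the second
one is estimated in Lemma \ref{l62}. As the mean of $\nu'(\Gamma)$ is
$\nu(\Gamma)$, the proposition follows from \eqref{69}.
\end{proof}

\section{Mixing in a block}\label{s7}

In this section we prove Proposition \ref{p2}. We first describe the
defects which occur with probability at least a power of $V$, and then
show how to remove them.

\smallskip\noindent{\bf Profiles.} Let $\ms X$ be the unit ball of
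$L^\infty(\bb R^d,\bb R^N)$ with the weak$^*$ topology. It is compact
and metrizable. The profile of $\sigma$ is the element
$\sigma^r(u)=\sigma_{\lfloor ru\rfloor}$ of $\ms X$. For a cube
$\Lambda\subset\bb R^d$, let $\Lambda_r=r\Lambda\cap\bb Z^d$, seen as a
subset of $\bb T_L$. Define
\begin{equation*}
\mc E(w)\;=\;\Vert w\Vert^2\;=\;\frac\lambda4\iint
\frac{|w(u)-w(u')|^2}{|u-u'|^{d+\alpha}}\,du\,du'\;,
\end{equation*}
and let $\mc E_Q$ be the same integral restricted to $Q\times Q$. Let
$\mc H\subset L^{2d/(d-\alpha)}$ be the completion of $C^\infty_c$ for
$\Vert\cdot\Vert$. Denote by $\ms K$ the set of profiles $w=w_\infty+v$
such that
\begin{equation*}
w_\infty\text{ is constant}\;,\qquad v\in\mc H\;,\qquad \mc E(v)\le5\;,
\qquad |w|=m\ \text{ a.e.}
\end{equation*}
Note that $|w_\infty|=m$. By Rellich's theorem, $\ms K$ is compact in
$\ms X$.

\begin{lemma}\label{l71}
If $\ms F\subset\ms X$ is closed and disjoint from $\ms K$, then
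$\mu(\sigma^r\in\ms F)\le CV^{-5}$.
\end{lemma}

\begin{proof}
By compactness, it is enough to prove the bound for some neighborhood of
each $w\notin\ms K$.

Assume first that $2\mc E(w,\varphi)-\mc E(\varphi)>5$ for some
$\varphi\in C^\infty_c$. Let $\varphi_r(x)=\varphi(x/r)$. Uniformly in
$\sigma$,
\begin{equation*}
\langle\sigma,\mathsf A\varphi_r\rangle-\tfrac12\langle\varphi_r,
\mathsf A\varphi_r\rangle\;=\;\big(2\mc E(\sigma^r,\varphi)-\mc E(\varphi)
+o(1)\big)\log V\;.
\end{equation*}
Since $\mc E(\cdot,\varphi)$ is continuous on $\ms X$, the bound follows
from \eqref{gd}.

If there is no such $\varphi$, the Riesz theorem provides $v\in\mc H$
with $\mc E(v)\le5$ and $(-\Delta)^{\alpha/2}(w-v)=0$. By Liouville's
theorem, $w-v$ is constant. As $w\notin\ms K$, there are then a cube
$\Lambda$ and $\eta>0$ such that the quadratic mean of $|w|-m$ over
$\Lambda$ exceeds $3\eta$.

Denote by $[\,\cdot\,]$ the quadratic mean over $x\in\Lambda_r$. For all
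small $\varepsilon$, there is a neighborhood of $w$ on which
$[\,|M_{\lceil\varepsilon r\rceil}|-m\,]>2\eta$ for large $L$. It is
therefore enough to show that, for some $\ell$ and all small
$\varepsilon$,
\begin{equation}\label{71}
\mu\big([\,|M_\ell|-m\,]\ge\eta\big)\le V^{-5}\;,\qquad
\mu\big([\,M_\ell-M_{\lceil\varepsilon r\rceil}\,]\ge\eta\big)\le V^{-5}\;.
\end{equation}

By Lemma \ref{l41}, if $\ell$ is a large power of $2$, every translation
invariant Gibbs state gives $(|M_\ell|-m)^2$ a mean below $\eta^2/2$.
Spatial averages of a local function satisfy a large deviations upper
bound at the speed of the volume, with a rate which vanishes only at the
means of these states \cite[Theorem 15.45]{georgii}. Changing the
boundary condition costs a factor $e^{o(r^d)}$. Hence the first
probability in \eqref{71} is at most $e^{-cr^d}$.

For the second one, let $\mathsf P\sigma$ be the restriction of
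$M_\ell-M_{\lceil\varepsilon r\rceil}$ to $\Lambda_r$, and let
$\mathsf S=\mathsf P\mathsf A^{-1}\mathsf P^*$. The symbol of the
difference of the two averages is bounded by
$C\min\{1,\varepsilon r|k|\}$, so
$\Vert\mathsf S\Vert\le C(\varepsilon r)^\alpha$. By \eqref{42},
${\rm Tr}\,\mathsf S\le C\ell^{\alpha-d}|\Lambda_r|$. Integrating
\eqref{gd} against a Gaussian vector gives
\begin{equation*}
\mu\big(e^{\vartheta|\mathsf P\sigma|^2/2}\big)\;\le\;
\det(1-\vartheta\mathsf S)^{-N/2}\;\le\;e^{N\vartheta\,{\rm Tr}\,\mathsf S}
\qquad\text{for }\ \vartheta=c(\varepsilon r)^{-\alpha}\;.
\end{equation*}
For large $\ell$, the second probability is thus at most
$\exp\{-c\eta^2|\Lambda|\varepsilon^{-\alpha}\log V\}$. This proves
\eqref{71}.
\end{proof}

\smallskip\noindent{\bf Shrinking a defect.} Since $\alpha<1$, the
fractional Hardy inequality \cite[Theorem 1.4.4.4]{grisvard} states
that, on a cube $Q$ of side $\eta$,
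\begin{equation*}
\int_Q\frac{|v(u)|^2}{{\rm dist}(u,\partial Q)^\alpha}\,du\;\le\;
C\Big\{\mc E_Q(v)+\eta^{-\alpha}\int_Q|v|^2\Big\}\;.
\end{equation*}
Hence, for any grid of mesh $\eta$ with cells $Q$,
\begin{equation}\label{72}
\mc E(v)\;\le\;C\Big\{\sum_Q\mc E_Q(v)+\eta^{-\alpha}\int|v|^2\Big\}\;.
\end{equation}
By the H\"older and Sobolev inequalities, it follows that
$\Vert v\mb 1_\Lambda\Vert\le C\Vert v\Vert$ for all $v\in\mc H$ and all
cubes $\Lambda$. By density, $\Vert v\mb 1_{\Lambda^c}\Vert\to0$ as
$\Lambda\uparrow\bb R^d$.

Fix $\delta\in(0,1)$. A field of rotations $g:\bb T_L\to SO(N)$ acts by
$(g\sigma)_x=g_x\sigma_x$, and this action preserves $d\sigma$.

\begin{lemma}\label{l72}
Let $w=w_\infty+v\in\ms K$. Let $\Lambda$ be a cube centered at the
origin such that $\Vert v\mb 1_{\Lambda^c}\Vert\le\delta/20$, and let
$\ms C$ be an open set containing $w_\infty+v\mb 1_{\Lambda^c}$. There
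are a neighborhood $\ms U$ of $w$ and, for large $L$, fields of
rotations $g^0={\rm Id},g^1,\dots,g^n$, with $n\le Cr^d$, such that:
\begin{enumerate}
\item[(i)] $g^i$ and $g^{i+1}$ differ at a single site, which belongs to
$\Lambda_r$;
\item[(ii)] if $\sigma^r\in\ms U$, then
$H(g^i\sigma)\le H(\sigma)+\delta\log V$ for all $i$, and
$(g^n\sigma)^r\in\ms C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $\Lambda$ into cubes $Q$ of side $\eta$. By averaging, $w$ takes
in each $Q$ a value $w_Q$, of length $m$, such that
$\int_Q|w-w_Q|^2\le C\eta^\alpha\mc E_Q(w)$. Let $O:\bb R^d\to SO(N)$ be
the identity outside $\Lambda$ and, on each $Q$, a constant rotation
which maps $w_\infty$ to $w_Q$. Set
\begin{equation*}
\tilde v\;=\;Ow_\infty-w_\infty\;,\qquad
z\;=\;(O^{-1}w-w_\infty)\,\mb 1_\Lambda\;.
\end{equation*}
As $\eta\to0$, $\sum_Q\mc E_Q(w)\to0$. By \eqref{72}, both
$\eta^{-\alpha}\int|z|^2$ and $\mc E(z)$ vanish.

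For $s\in[s_0,1]$, let $g_s(u)=O(u/s)\,O(u)^{-1}$. Then $g_1={\rm Id}$,
$g_s={\rm Id}$ outside $\Lambda$, and
\begin{equation}\label{73}
g_sw\;=\;w_\infty+\tilde v(\cdot/s)+O(\cdot/s)\,z+v\mb 1_{\Lambda^c}\;.
\end{equation}
The rotation $O(\cdot/s)$ is constant on the cells of a grid of mesh
$s\eta$. By \eqref{72} for this grid, $\Vert O(\cdot/s)z\Vert\to0$ as
$\eta\to0$, uniformly in $s\in[s_0,1]$. Taking $s=1$ in \eqref{73} gives
$\Vert\tilde v\Vert\le\Vert v\Vert+\delta/20+o(1)$. By scaling,
\begin{equation*}
\Vert\tilde v(\cdot/s)\Vert\;=\;s^{(d-\alpha)/2}\,\Vert\tilde v\Vert
\;\le\;\Vert\tilde v\Vert\;.
\end{equation*}
Hence $\Vert g_sw\Vert\le\Vert v\Vert+\delta/10+o(1)$. Choosing first
$s_0$ and then $\eta$ small, we obtain
\begin{equation}\label{74}
\sup_{s_0\le s\le1}\big\{\mc E(g_sw)-\mc E(w)\big\}\;<\;\delta/2\;,
\qquad g_{s_0}w\in\ms C\;.
\end{equation}

We transfer this to the lattice. For $w'\in\ms X$, let
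\begin{equation*}
\mc D_s(w')\;=\;\frac\lambda2\iint
\frac{w'(u)\cdot\big({\rm Id}-g_s(u)^{-1}g_s(u')\big)\,w'(u')}
{|u-u'|^{d+\alpha}}\,du\,du'\;,
\end{equation*}
so that $\mc D_s(w)=\mc E(g_sw)-\mc E(w)$. The discontinuities of $g_s$
lie in a bounded number of hyperplanes, inside the closure of $\Lambda$.
The region $|u-u'|\le\zeta$ therefore contributes $O(\zeta^{1-\alpha})$.
It follows that the kernel is integrable and depends continuously on $s$
in $L^1$, so that $\sup_s\mc D_s$ is continuous on $\ms X$. The same
bound for the Riemann sums shows that, uniformly in $\sigma$ and $s$,
\begin{equation*}
H\big(g_s(\cdot/r)\,\sigma\big)-H(\sigma)\;=\;
\big(\mc D_s(\sigma^r)+o(1)\big)\log V\;.
\end{equation*}
Here the nearest-neighbor couplings contribute $O(r^{d-1})=o(\log V)$.

As $s$ decreases from $1$ to $s_0$, each $g_s(x/r)$ changes a bounded
number of times, and $O(r^{d-1})$ sites change simultaneously. Perform
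these changes one at a time. This defines $g^0,\dots,g^n$ and adds
$O(r^{d-1})$ to the energy. Assertion (ii) now follows from \eqref{74}
if $\ms U$ is small enough.
\end{proof}

Two configurations without defects can be joined by the usual canonical
path \cite{mart}. Let $\nu$ be the law of $\sigma_{\Lambda_r}$ under
$\mu$ given an arbitrary configuration outside $\Lambda_r$, and let
$D_\nu(f)=\sum_{x\in\Lambda_r}\nu(|\nabla_xf|^2)$. The conditional
densities of a single spin are bounded above and below. Hence, rotating
$\sigma_x$ by a fixed rotation, or replacing it by an independent spin
with a bounded density, changes $f$ by at most $C\nu(|\nabla_xf|^2)$ in
mean square.

\begin{lemma}\label{l73}
Fix a cube $\Lambda$ and a constant $w_\infty$. There is an open set
$\ms C$, containing all profiles equal to $w_\infty$ on $\Lambda$, such
that for large $L$ and all boundary conditions,
\begin{equation*}
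\iint_{\sigma^r,\,\xi^r\in\ms C}\big(f(\sigma)-f(\xi)\big)^2\,
\nu(d\sigma)\,\nu(d\xi)\;\le\;V^{2\delta}\,D_\nu(f)\;.
\end{equation*}
\end{lemma}

\begin{proof}
Order $\Lambda_r$ lexicographically. For an initial segment $U$, let
$(\sigma',\xi')$ be obtained from $(\sigma,\xi)$ by exchanging the spins
in $U$. Then
\begin{equation*}
H(\sigma')+H(\xi')-H(\sigma)-H(\xi)\;=\;
\sum_{x\in U,\,y\in\Lambda_r\setminus U}J_{xy}\,
(\sigma_x-\xi_x)\cdot(\sigma_y-\xi_y)\;.
\end{equation*}
The set $U$ differs from a set $\{x\in\Lambda_r:x_1<br\}$ by
$O(r^{d-1})$ sites. Up to $o(\log V)$, the sum is therefore $\log V$
times a quadratic form in $(\sigma^r-\xi^r)\mb 1_\Lambda$, with kernel
$\lambda|u-u'|^{-d-\alpha}\mb 1\{u_1<b<u'_1\}$. As $b$ varies, these
kernels form a compact subset of $L^1(\Lambda\times\Lambda)$. We may
thus choose $\ms C$ so that the sum is at most $\delta\log V$ whenever
$\sigma^r,\xi^r\in\ms C$.

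Go from $\sigma$ to $\xi$ by replacing the spins in order, and apply the
Schwarz inequality. In the step at the site $x$, change variables to
$(\sigma',\xi')$, where $U$ is the set of sites before $x$. This costs a
factor $V^\delta$, and the step becomes the replacement of $\sigma'_x$
by $\xi'_x$. The total is at most $Cr^dV^\delta D_\nu(f)$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{p2}}]
Assume that $\Vert f\Vert_\infty\le1$, and let $B\in\ms B$ contain the
origin. Fix $w=w_\infty+v\in\ms K$. Choose a centered cube $\Lambda$
such that $B\subset\Lambda_r$ and
$\Vert v\mb 1_{\Lambda^c}\Vert\le\delta/20$, and let $\ms C$ be given by
Lemma \ref{l73}.

Lemma \ref{l72} applies, with the same $\Lambda$ and $\ms C$, to every
element of the compact set $\{w'\in\ms K:w'=w\text{ on }\Lambda^c\}$.
Cover this set by finitely many of the resulting open neighborhoods,
$\ms U_1,\dots,\ms U_p$, and let $\ms U$ be their union. We identify a
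set of profiles with the corresponding set of configurations. We claim
that, for all boundary conditions,
\begin{equation}\label{75}
\Var_\nu f\;\le\;V^{5\delta}\,D_\nu(f)+4\,\nu(\ms U^c)\;.
\end{equation}

This is clear if $\nu(\ms U)<1/2$. Otherwise, Lemma \ref{l72}(ii) gives
$\nu(\ms U_j)\le V^\delta\nu(\ms C)$, so that
$\nu(\ms C)\ge V^{-\delta}/2p$. Let $\bar f$ be the mean of $f$ on
$\ms C$. By Lemma \ref{l73},
$\int_{\ms C}(f-\bar f)^2d\nu\le CV^{3\delta}D_\nu(f)$. On $\ms U_j$,
each change of variables $\sigma\mapsto g^i\sigma$ costs at most a
factor $V^\delta$. Hence
\begin{align*}
\int_{\ms U_j}(f-\bar f)^2\,d\nu\;&\le\;2n\sum_{i<n}\int_{\ms U_j}
\big(f(g^{i+1}\sigma)-f(g^i\sigma)\big)^2d\nu
+2V^\delta\int_{\ms C}(f-\bar f)^2\,d\nu\\
&\le\;CV^{4\delta}\,D_\nu(f)\;,
\end{align*}
which proves \eqref{75}.

It remains to average over the boundary conditions. No element of the
compact set $\ms K\setminus\ms U$ agrees with $w$ on $\Lambda^c$. There
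is thus a closed neighborhood $\ms N$ of $w$, depending only on the
restriction to $\Lambda^c$, such that $\ms N\cap\ms K\subset\ms U$. Let
$\ms N'$ be an open neighborhood of $w$ of the same kind, whose closure
lies in the interior of $\ms N$. Let $G_w$ be the event that $\sigma$
agrees outside $\Lambda_r$ with some configuration in $\ms N'$. For
large $L$, $\ms N'\subset G_w\subset\ms N$. By Lemma \ref{l71},
$\mu(G_w\setminus\ms U)\le CV^{-5}$. Since $G_w$ depends only on the
spins outside $\Lambda_r\supset B$, \eqref{75} yields
\begin{equation*}
\mu\big((f-f_B)^2\,;\,G_w\big)\;\le\;V^{5\delta}\sum_{x\in\Lambda_r}
\mu(|\nabla_xf|^2)+CV^{-5}\;.
\end{equation*}

Finitely many of the sets $\ms N'$ cover $\ms K$. By Lemma \ref{l71},
the complement of their union has probability at most $CV^{-5}$.
Therefore
\begin{equation*}
\mu\big((f-f_B)^2\big)\;\le\;CV^{5\delta}\sum_{|x|\le Cr}
\mu(|\nabla_xf|^2)+CV^{-5}\;.
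\end{equation*}
Sum over the translates of $B$. Since $r^d=V^{o(1)}$ and $\delta$ is
arbitrary, the proposition is proved.
\end{proof}

\section{Appendix}

We collect here the two general estimates used in the article.

\smallskip\noindent{\bf Stochastic localization} \cite{eldan, ce}. Let
$\zeta$ be a bounded random vector under a probability measure $\nu$.
Let $Q_t$ be deterministic, locally bounded, positive semi-definite
matrices, and let $B$ be an independent Brownian motion. Observe the
process
\begin{equation}\label{loc}
h_t\;=\;\int_0^tQ_s\zeta\,ds+\int_0^tQ_s^{1/2}\,dB_s\;.
\end{equation}
Given $\mc F_t=\sigma(h_s:s\le t)$, the conditional measure $\nu_t$ has
a density with respect to $\nu$ proportional to
$\exp\{\langle h_t,\zeta\rangle-\frac12\int_0^t\langle\zeta,Q_s\zeta\rangle
ds\}$. The martingale $\nu_t(f)$ has quadratic variation
$\int|Q_t^{1/2}\Cov_{\nu_t}(f,\zeta)|^2dt$.

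Let $\tau$ be a stopping time with values in $[s,T]$. Suppose that
$\Vert Q_t^{1/2}\Cov_{\nu_t}(\zeta)Q_t^{1/2}\Vert\le\gamma(t)$ on
$[s,\tau)$, with $\gamma$ deterministic. By the Schwarz inequality, the
process $\exp\{\int_s^t\gamma\}\Var_{\nu_t}f$, stopped at $\tau$, is a
submartingale. Hence
\begin{equation}\label{locineq}
\Var_{\nu_s}f\;\le\;\exp\Big\{\int_s^T\gamma(t)\,dt\Big\}\,
E\big[\Var_{\nu_\tau}f\,\big|\,\mc F_s\big]\;.
\end{equation}

\smallskip\noindent{\bf The Lee--Yang estimate.} On a finite set of
sites, consider the weight
\begin{equation*}
\exp\Big\{\sum_{x<y}J_{xy}\,\sigma_x\cdot\sigma_y+\sum_{x\le y}J'_{xy}\,
\sigma^1_x\sigma^1_y+\sum_xh_x\cdot\sigma_x\Big\}\,d\sigma\;,
\end{equation*}
with arbitrary $J_{xy},J'_{xy}\ge0$. Let $Z(h)$ be its total mass and
$\langle\cdot\rangle_h$ the normalized expectation. Write
$h_x=(h^1_x,h_x^\perp)$. Assertion (a) below is a form of the Lee--Yang
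theorems of \cite{asano, sf, dunlop, ls}; we include a proof of the
exact statement we need. The passage from a zero-free region to a
covariance bound follows the idea of \cite{clv}.

\begin{lemma}\label{ly}
Let $N\in\{2,3\}$.
\begin{enumerate}
\item[(a)] If $\Re h^1_x>|\Im h^\perp_x|$ for all $x$, then $Z(h)\ne0$.
\item[(b)] If $h$ is real and $h^1_x>0$ for all $x$ then, for all
$v_y\in\bb R^N$,
\begin{equation*}
\Big|\Cov\Big(\sigma_x,\sum_yv_y\cdot\sigma_y\Big)\Big|\;\le\;
2\,\langle\sigma^1_x\rangle\,\max_y\frac{|v_y|}{h^1_y}\;,\qquad
\Var\Big(\sum_yv_y\cdot\sigma_y\Big)\;\le\;
2\sum_y\frac{\langle\sigma^1_y\rangle}{h^1_y}\,|v_y|^2\;.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N=3$. Parametrize the complexified sphere by
\begin{equation*}
\sigma^1=\frac{1-zw}{1+zw}\;,\qquad\sigma^2+i\sigma^3=\frac{2z}{1+zw}\;,
\qquad\sigma^2-i\sigma^3=\frac{2w}{1+zw}\;\cdot
\end{equation*}
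The real sphere is $\{w=\bar z\}$. Call a polynomial $F$ in the spins
\emph{stable} if it does not vanish when all $|z_x|,|w_x|<1$. Products
of stable polynomials are stable.

\smallskip\noindent{\sl A. Stable factors.} For $|z|,|w|<1$,
\begin{equation*}
|\Im\sigma^\perp|\;=\;\frac{|z(1-|w|^2)-\bar w(1-|z|^2)|}{|1+zw|^2}\;<\;
\frac{1-|zw|^2}{|1+zw|^2}\;=\;\Re\sigma^1\;.
\end{equation*}
Let $\Re c\ge0$, $0<\varepsilon<1$, and let $n$ be a real vector with
$|n|\le1$. The previous inequality shows that
$c+\sigma^1_x+i\,n\cdot\sigma^\perp_x$, $1+c\,\sigma^1_x$ and
$1+\varepsilon\sigma^1_x\sigma^1_y$ are stable. So is
$1+\varepsilon\,n\cdot\sigma^\perp_x$, whose numerator is
$1+bz+\bar bw+zw$ with $|b|<1$. Finally,
\begin{equation*}
1+\varepsilon\,\sigma\cdot\sigma'\;=\;1-\varepsilon+2\varepsilon\,
\frac{(1+zw')(1+z'w)}{(1+zw)(1+z'w')}\;\cdot
\end{equation*}
The fraction is a cross-ratio. It is negative only if $\{w,w'\}$ and
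$\{-1/z,-1/z'\}$ separate each other on a common circle. This is
impossible, because a circle meets the unit disc in a connected set.
Hence $1+\varepsilon\,\sigma_x\cdot\sigma_y$ is stable.

\smallskip\noindent{\sl B. Integration.} Let $F$ be stable, of degree at
most $k$ in a given spin, and write
$(1+zw)^kF=\sum_{i,j\le k}p_{ij}z^iw^j$. The integral of $F$ over this
spin is the value at $\rho=1$ of
\begin{equation*}
\frac1{k+1}\sum_j\binom kj^{-1}p_{jj}\,\rho^j\;.
\end{equation*}
For $|\rho|<1$, this expression is stable in the other spins. Indeed, by
the Grace--Walsh--Szeg\H o theorem, the polarization of
$\sum p_{ij}z^iw^j$ in $z_1,\dots,z_k,w_1,\dots,w_k$ has no zero in the
polydisc. By Asano's lemma, if $A+Bz+Cw+Dzw$ has no zero in the bidisc,
then $A+D\rho\ne0$ for $|\rho|<1$. Apply this to each pair $(z_i,w_i)$.

Repeat the operation at all sites and let $\rho\uparrow1$. By Hurwitz's
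theorem, if a family of stable polynomials of bounded degree depends
holomorphically on a parameter in a half-plane, its integral has either
no zero or vanishes identically. The same holds for locally uniform
limits of such integrals.

\smallskip\noindent{\sl C. Conclusion.} Let $h$ be as in (a). Split
$h_x\cdot\sigma_x$ into the three terms $\Re h_x^\perp\cdot\sigma_x^\perp$,
$i\Im h^1_x\,\sigma^1_x$ and
$\Re h^1_x\,\sigma^1_x+i\Im h_x^\perp\cdot\sigma_x^\perp$. Since
$e^u=\lim(1+u/k)^k$, step A shows that the weight, multiplied by
$\exp\{\zeta\sum_x\sigma^1_x\}$ with $\Re\zeta>0$, is a limit of stable
polynomials. This remains true after inserting a factor
$c+\sigma^1_x+i\,n\cdot\sigma_x^\perp$. The integrals do not vanish
identically in $\zeta$, because as $\zeta\to+\infty$ they concentrate on
the configuration $\sigma^1\equiv1$. By step B they have no zero. As the
condition in (a) is open, the shift by $\zeta$ can be absorbed in $h$.
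We obtain (a), and also
\begin{equation}\label{81}
\Re\,\langle\sigma^1_x+i\,n\cdot\sigma^\perp_x\rangle_h\;>\;0\;.
\end{equation}
For $N=2$, insert at each site the $k$-th power of the stable factor
$(\sigma^1+i\sigma^2)(\sigma^1-i\sigma^2)=1-(\sigma^3)^2$, normalize,
and let $k\to\infty$.

To prove (b), assume that $|v_y|\le h^1_y$ for all $y$. For $|\zeta|<1$,
the field $h+\zeta v$ satisfies the condition in (a). By \eqref{81},
$\varphi(\zeta)=\langle\sigma^1_x+i\,n\cdot\sigma_x^\perp\rangle_{h+\zeta v}$
maps the unit disc into the right half-plane. Hence
$|\varphi'(0)|\le2\Re\varphi(0)$. Optimizing over $n$ gives the first
bound. This bound says that the matrix with blocks
$\langle\sigma^1_x\rangle^{-1}\Cov(\sigma_x,\sigma_y)\,h^1_y$ has norm at
most $2$ on $\ell^\infty$, and hence spectral radius at most $2$. It is
similar to the symmetric matrix $\mathsf D^{-1/2}\Cov(\sigma)\mathsf
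D^{-1/2}$, where $\mathsf D$ is diagonal with entries
$\langle\sigma^1_y\rangle/h^1_y$. This gives the second bound.
\end{proof}

\end{document}
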